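# Counting bound states in the plane: two-sided estimates and exact criteria for semiclassical growth and Weyl's law

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every positive Radon measure $\mu$ on $\mathbb R^2$ we determine the number of eigenvalues of $-\Delta-\mu$ below any energy $-\kappa^2\le0$, up to absolute constants in the count and in the coupling. It is the maximal number of disjoint discs and annuli that pass an explicit test. We deduce necessary and sufficient conditions, in terms of one explicit integral, for semiclassical growth of the number of bound states and for Weyl's law. We also characterize the non-atomic measures with a unique weakly coupled bound state and find its asymptotics for all of them.

## 1. Introduction

We identify $\mathbb R^2$ with $\mathbb C$ and write $D(z,r)$ for open discs. Measures are positive Radon measures, $|\mu|=\mu(\mathbb R^2)$, and a function $V\ge0$ is identified with $V\,dx$. Test functions are real, Lipschitz and compactly supported. The letter $C$ denotes absolute constants.

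For $\kappa\ge0$ put $E_\kappa(u)=\int(|\nabla u|^2+\kappa^2u^2)\,dx$. Let $N_\kappa(\mu)$ be the supremum of the dimensions of spaces of test functions on which $E_\kappa(u)-\int u^2d\mu$ is negative definite, and let $N=N_0$. Whenever the form defines a self-adjoint operator $-\Delta-\mu$, the number $N_\kappa(\mu)$ is the dimension of its spectral subspace for $(-\infty,-\kappa^2)$.

### Previous results

In dimension $d\ge3$, by the Cwikel–Lieb–Rozenblum theorem, $V\in L^{d/2}$ is necessary and sufficient both for semiclassical growth and for Weyl's law. In the plane these properties read, as $\alpha\to\infty$,
$$N(\alpha V)=O(\alpha),\tag{S}$$
$$\alpha^{-1}N(\alpha V)\to\frac1{4\pi}\int V\,dx<\infty,\tag{W}$$
and $V\in L^1$ implies neither. The following is known.

- Grigor'yan, Netrusov and Yau [GNY] proved $N(V)\ge c\int V$.
- Solomyak [So], Birman and Laptev [BL], Grigor'yan and Nadirashvili [GN], Laptev and Solomyak [LS2] and Shargorodsky [Sh] proved upper bounds involving logarithmic weights and $L^q$ or $L\log L$ norms. Karuhanga and Shargorodsky [KaS] treated densities with respect to Ahlfors regular measures. These bounds can be infinite when $N$ is finite.
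- Birman and Laptev [BL] showed that (S) does not imply (W), and that growth of any order $\alpha^p$, $p>1$, occurs.
- Laptev and Solomyak characterized (S) and (W) for radial potentials [LS1]. This was extended to potentials whose non-radial part satisfies an additional integrability condition [LS2, Sh]. The description of all potentials satisfying (S) or (W) is stated as an open problem in [LS2]; see also [R, §1].
- At weak coupling, Simon [Si] found the asymptotics of the unique bound state. Kondej and Lotoreichik [KL] obtained the constant prefactor for compactly supported Kato class measures and left non-compact supports open. Behrndt, Siegl and Weber [BSW] weakened Simon's hypotheses, allowing sign changes, at the cost of uniqueness. They also remark that for their potentials a logarithmic moment gives the second term.

### New results

**Definition.** A *trap* for $\mu$ is a set of one of two kinds.

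- A *disc trap* is a disc $D(z,2r)$ such that the square $Q=z+[-r/2,r/2)^2$ satisfies
$$\iint_{Q\times Q}\log\frac{2r}{|x-y|}\,d\mu(x)\,d\mu(y)>\mu(Q).\tag{1}$$
- A *ring trap* is an annulus $\{re^{-L}<|x-z|<re^{2L}\}$ with $L\ge1$ such that
$$L\,\mu\big(\{r\le|x-z|\le re^L\}\big)>1.\tag{2}$$

Let $P_\kappa(\mu)$ be the supremum of the number of pairwise disjoint traps of outer radius at most $1/\kappa$.

**Theorem 1.** *For every measure $\mu$ and every $\kappa\ge0$,*
$$P_\kappa(\mu/16)\le N_\kappa(\mu)\le C\,P_\kappa(C\mu).$$

For a finite measure define
$$R_\mu(x)=\inf_{r>0}\ r\exp\frac1{\mu(D(x,r))},\qquad \sigma_\mu(x)=\mu\big(D(x,R_\mu(x))\big),\qquad \Phi(\mu)=\int\frac{d\mu}{\sigma_\mu},$$
with $1/0=\infty$. Up to a constant in the coupling, $re^{1/m}$ is the size of the weakly coupled state bound by a mass $m$ spread over a disc of radius $r$. Thus $R_\mu(x)$ is the shortest binding length available at $x$.

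To treat infinity like any other point, let $\mu^\flat$ be the image of $\mu$ under the folding map $\vartheta(x)=x/\max(1,|x|^2)$. For a potential,
$$V^\flat(x)=\big(V(x)+|x|^{-4}V(x/|x|^2)\big)\mathbf 1_{|x|<1}.$$

**Theorem 2.** *Let $\mu$ be non-atomic and $p\ge1$. Then $N(\alpha\mu)=O(\alpha^p)$ as $\alpha\to\infty$ if and only if $\mu$ is finite and $\Phi(\alpha\mu^\flat)=O(\alpha^p)$. The case $p=1$ characterizes (S).*

**Theorem 3.** *Let $0\le V\in L^1(\mathbb R^2)$. Then (W) holds if and only if*
$$\lim_{\alpha\to\infty}\alpha^{-1}\Phi(\alpha V^\flat)=\frac1{2e}\int V\,dx.$$

**Theorem 4.** *For a non-atomic $\mu\neq0$ the following are equivalent.*

1. *$N(\alpha\mu)<\infty$ for some $\alpha>0$.*
2. *$N(\alpha\mu)=1$ for all small $\alpha>0$.*
3. *$\mu$ is finite, and for some $\varepsilon>0$ no square of side at most $4$ satisfies (1) for the measure $\varepsilon\mu^\flat$.*

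*In this case $-\Delta-\alpha\mu$ is defined by a closed form on $H^1$ for small $\alpha$. As $\alpha\to0$, its negative eigenvalue satisfies*
$$\lambda(\alpha)=-(C_\mu+o(1))\,e^{-4\pi/(\alpha|\mu|)},\qquad C_\mu=4\exp\Big(-2\gamma-\frac2{|\mu|^2}\iint\log|x-y|\,d\mu\,d\mu\Big),$$
*where $\gamma$ is Euler's constant. We have $C_\mu>0$ if $\int\log_+|x|\,d\mu<\infty$, and $C_\mu=0$ otherwise.*

In [KL] the constant $\gamma$ appears with the opposite sign, owing to a sign slip in the expansion of $K_0$. We do not treat sign-changing potentials or seek good constants.

Counting eigenvalues by disjoint cubes in dimension $d\ge3$ goes back to Fefferman and Phong [F] and Kerman and Sawyer [KeS]. Condition (1) and Lemma 5 are logarithmic forms of the Kerman–Sawyer test. Disjoint annuli were used for lower bounds by Korevaar [Ko] and in [GNY]. The radius $R_\mu$ is in the spirit of Otelbaev's function, recently used for measures in the subcritical case [O]. Inversion is used as in [Sh].

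### Standard tools

We use two classical inequalities, valid for arbitrary measures.

*Carleson embedding.* Suppose numbers $a_Q\ge0$, indexed by the dyadic subsquares of a square, satisfy $\sum_{Q'\subset Q}a_{Q'}\le A\mu(Q)$ for all $Q$. Then $\sum_Q a_Q\big(\mu(Q)^{-1}\int_Qf\,d\mu\big)^2\le4A\int f^2d\mu$.

*Hardy's inequality* [M]. If $\nu$ is a measure on $(0,\infty)$ with $\nu([L,\infty))\le A/L$ for all $L>0$, then $\int v^2d\nu\le4A\int_0^\infty v'^2dt$ whenever $v(0)=0$.

The negative index of quadratic forms is subadditive, so
$$N(\mu_1+\mu_2)\le N(\mu_1/\theta)+N(\mu_2/(1-\theta)),\qquad 0<\theta<1.\tag{3}$$
Since $N_\kappa$ is defined by finite-dimensional spaces, it is continuous under increasing limits of measures, and $N_\kappa\uparrow N$ as $\kappa\downarrow0$.

## 2. Proof of Theorem 1

### 2.1. The lower bound

It suffices to find, for each trap for $\mu$ of outer radius $R\le1/\kappa$, a test function that vanishes outside the trap and satisfies $E_\kappa(u)<16\int u^2d\mu$.

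For a ring, let $u=1$ on the set in (2), and let $u$ decrease to $0$ linearly in $\log|x-z|$ on both sides. Then $\int|\nabla u|^2=4\pi/L$, $\kappa^2\int u^2\le\pi/(2L^2)$ and $\int u^2d\mu>1/L$.

For a disc, take $z=0$. For $x,y\in Q$ the Green function of $D=D(0,2r)$ satisfies
$$G(x,y)=\frac1{2\pi}\log\frac{|4r^2-x\bar y|}{2r|x-y|}\ge\frac1{2\pi}\log\frac{7r}{4|x-y|}\ge\frac1{4\pi}\log\frac{2r}{|x-y|}.$$
The energy $\iint_{Q\times Q}G\,d\mu\,d\mu$, finite or not, is the supremum of $(\int_Qu\,d\mu)^2/\int|\nabla u|^2$ over $u\in C_c^\infty(D)$. By (1) and Cauchy–Schwarz, some such $u$ has $\int|\nabla u|^2<4\pi\int u^2d\mu$. Finally, $\kappa^2\int u^2\le\frac15\int|\nabla u|^2$, since the first Dirichlet eigenvalue of the unit disc exceeds $5$.

### 2.2. Two lemmas

Write $\ell(Q)$ and $z_Q$ for the side and centre of a half-open square, and $u_Q$ for the Lebesgue mean of $u$ over it.

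**Lemma 5.** *Suppose (1) fails for a square $W$ and for all its dyadic subsquares. Then $\mu(W)\le3$, and every Lipschitz $u$ satisfies*
$$\int_W|u-u_W|^2d\mu\le C\int_W|\nabla u|^2dx.$$

*Proof.* The number of dyadic $Q'\subset Q$ containing two given points $x,y\in Q$ is at most $3\log(2\ell(Q)/|x-y|)$. Hence $\sum_{Q'\subset Q}\mu(Q')^2\le3\mu(Q)$. In particular $\mu(W)\le3$.

By telescoping and Poincaré's inequality, for every $x\in W$,
$$|u(x)-u_W|\le C\sum_{x\in Q\subset W}\ell(Q)^{-1}\int_Q|\nabla u|.$$
Let $f\ge0$, $f^Q=\int_Qf\,d\mu$ and $g=\sum_Q f^Q\ell(Q)^{-1}\mathbf 1_Q$. Then $\int_Wf|u-u_W|\,d\mu\le C\int_W g|\nabla u|\,dx$. By Carleson embedding,
$$\int g^2dx\le2\sum_Q\sum_{Q'\subset Q}f^Qf^{Q'}\frac{\ell(Q')}{\ell(Q)}=4\sum_Q(f^Q)^2\le48\int f^2d\mu.$$
Duality completes the proof. ∎

For a trap $T$ with centre $z$, inner radius $\rho$ (zero for a disc) and outer radius $R$, put $T^+=\{\rho/2\le|x-z|\le5R\}$.

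**Lemma 6.** *If $n=P_1(\mu)<\infty$, there is a set $Z$ of at most $2n$ points that meets $T^+$ for every trap $T$ of outer radius at most $1$.*

*Proof.* We adapt the greedy argument for piercing intervals. Fix $h>0$ and consider the traps with outer radius in $[h,1]$. Choose $T_1,T_2,\dots$ successively, each disjoint from its predecessors and with outer radius at most twice the infimum then available. The process stops after at most $n$ steps. Let $Z_h$ consist of the points $z_i\pm R_i$, where $z_i$ and $R_i$ are the centre and outer radius of $T_i$.

Any trap $T$ under consideration meets some $T_i$, and for the first such $i$ we have $R_i\le2R$. So both points $z_i\pm R_i$ lie within $5R$ of $z$. Also
$$\rho\le|z_i-z|+R_i\le2\max_\pm|z_i\pm R_i-z|.$$
Thus $Z_h$ meets $T^+$.

Regard $Z_h$ as a $2n$-tuple in the Riemann sphere, padded with $\infty$. Take a subsequential limit as $h\to0$ and discard $\infty$. Each $T^+$ is compact, so it meets the limit set. ∎

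### 2.3. The upper bound

By dilation and the limit $\kappa\downarrow0$, it suffices to treat $\kappa=1$, and we may assume $P_1(\mu)<\infty$. Take $Z$ from Lemma 6. We show that
$$\int u^2d\mu\le CE_1(u)\tag{4}$$
for all test functions satisfying certain linear conditions, at most $C\,\#Z$ in number. This gives $N_1(\mu/C)\le CP_1(\mu)$, as required. First impose $u=0$ at the atoms of $\mu$ in $Z$.

**Step 1: Whitney squares.** Call a dyadic square $Q$ admissible if $\ell(Q)\le1/2$ and $\operatorname{dist}(z_Q,Z)>20\ell(Q)$. Its dyadic subsquares are then admissible too. By Lemma 6, (1) fails for every admissible square.

The maximal admissible squares $W$ tile $\mathbb R^2\setminus Z$, and Lemma 5 applies to each. If $\ell=\ell(W)<1/2$, then
$$20\ell<\operatorname{dist}(z_W,Z)\le41\ell.$$
Put $K=10^4$ and $Y_W=Z\cap D(z_W,K\ell)$. Call $W$

- *large* if $\ell\ge1/K$;
- *exceptional* if $\ell<1/K$ and $\operatorname{diam}Y_W\ge\ell/K$;
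- a *neck square* otherwise.

On a large square, Lemma 5 gives $\int_Wu^2d\mu\le C\int_W(|\nabla u|^2+u^2)\,dx$.

**Step 2: there are at most $C\,\#Z$ exceptional squares.** Choose increasing sets $Z_j\subset Z$, $j\in\mathbb Z$, with $Z_j$ a maximal $2^{-j}$-separated subset. Fix an integer $q$ with $2^q>4K$.

Let $W$ be exceptional with $\ell=2^{-j}$. Approximating two points of $Y_W$ at distance at least $\ell/K$, we find two distinct points of $Z_{j+q}$ in $D(z_W,2K\ell)$. They are too close together to both lie in $Z_{j-q}$. So this disc contains a point of $Z_{j+q}\setminus Z_{j-q}$.

A given point of $Z$ lies in $Z_{j+q}\setminus Z_{j-q}$ for at most $2q$ values of $j$. For each $j$ it lies in boundedly many such discs. This proves the claim.

We impose $u_W=0$ on each exceptional square. Then $\int_Wu^2d\mu\le C\int_W|\nabla u|^2$ for these squares.

**Step 3: necks.** For nonempty $Y\subset Z$ put
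$$a_Y=\operatorname{diam}Y,\qquad b_Y=\min\big(1,\operatorname{dist}(Y,Z\setminus Y)\big).$$
Call $Y$ a *cluster* if $b_Y>100a_Y$. If $Y'$ meets $Y$ and is not contained in it, then $b_Y\le a_{Y'}$. Hence any two clusters are nested or disjoint, and there are at most $2\,\#Z$ of them.

For each cluster pick $z_Y\in Y$ and define its *neck*
$$A_Y=\{10a_Y<|x-z_Y|<b_Y/10\}.$$
The necks are pairwise disjoint. Indeed, if $Y\cap Y'=\emptyset$ then $|z_Y-z_{Y'}|\ge\max(b_Y,b_{Y'})$, and if $Y\subsetneq Y'$ then $A_Y\subset D(z_{Y'},2a_{Y'})$.

Fix a cluster. On $A_Y$ the coordinate $t=\log|x-z_Y|$ ranges over an interval $(t_-,t_+)$ of length $\Lambda\le\infty$. Let $v(t)$ be the mean of $u$ over the circle $|x-z_Y|=e^t$. Impose $v=0$ at each finite endpoint. We claim that
$$\int_{\{t_-+3\le t(x)\le t_+-3\}}v(t(x))^2d\mu(x)\le C\int_{A_Y}|\nabla u|^2.\tag{5}$$

We may assume $\Lambda\ge6$. Let $\nu$ be the image under $t$ of the part of $\mu|_{A_Y}$ appearing on the left. If $T\subset A_Y$ is an annulus centred at $z_Y$ with positive inner radius, then $T^+$ misses $Z$, so $T$ is not a trap. Therefore
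$$\nu([t_+-2L,t_+-L])\le1/L\qquad(1\le L\le\Lambda/3).$$
Summing over dyadic multiples of $L$, and using also $L=\Lambda/3$ when $\Lambda<\infty$, gives
$$\nu\{t:L\le t_+-t\le\Lambda/2\}\le3/L\qquad\text{for all }L>0.$$
The same holds at $t_-$ if it is finite. Hardy's inequality gives $\int v^2d\nu\le12\int_{t_-}^{t_+}v'^2dt$, which implies (5).

**Step 4: neck squares.** Let $W$ be a neck square of side $\ell$, and let $Y=Y_W$. Every point of $Y$ has distance between $20\ell$ and $42\ell$ from $z_W$. So $a_Y<\ell/K$ and $b_Y\ge(K-42)\ell$. Thus $Y$ is a cluster, and
$$W\subset B_W:=\{19\ell<|x-z_Y|<43\ell\}\subset\{t_-+3\le t\le t_+-3\}.$$

By the Poincaré and trace inequalities on $B_W$, which are scale invariant, $|u_W-v(t(x))|^2\le C\int_{B_W}|\nabla u|^2$ for $x\in W$. With Lemma 5 this gives
$$\int_Wu^2d\mu\le C\int_{B_W}|\nabla u|^2+3\int_Wv(t(x))^2d\mu.$$

If $x\in B_W$, then $18\ell\le\operatorname{dist}(x,Z)\le43\ell$ and $|x-z_W|\le85\ell$. Hence the sets $B_W$ have bounded overlap. Summing over all Whitney squares, and using (5) and the disjointness of the necks, we obtain (4). Theorem 1 is proved. ∎

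## 3. Bounding $N$ by $\Phi$

In Proposition 7 and Lemmas 8 and 9, $\mu$ is finite, non-atomic and supported in the closed unit disc.

**Proposition 7.** *For $p\ge1$,*
$$\limsup_{\alpha\to\infty}\alpha^{-p}N(\alpha\mu)\le C_p\Big(|\mu|+\limsup_{\alpha\to\infty}\alpha^{-p}\Phi(\alpha\mu)\Big).$$

*Proof.* Put $\tau_\beta(x)=\mu(D(x,R_{\beta\mu}(x)))$. Then $\Phi(\beta\mu)=\int d\mu/\tau_\beta$ is nondecreasing in $\beta$, and we may assume it is always finite. We have
$$\sum_{s\in2^{\mathbb Z}}s^{-1}\mu\{\tau_\beta\le s\}\le2\Phi(\beta\mu).\tag{6}$$

Suppose that $\mu(D(z,a))\ge s/2$ and $\mu(D(z,ae^\ell))\le s$. Then:

**(a)** if $\beta s\ell\ge2$, then $\tau_\beta(z)\le s$;

**(b)** if $\beta s\ell\ge4$ and $\ell\ge2$, then $\tau_\beta\le s$ on all of $D(z,a)$.

Statement (a) follows from the definition. For (b), use the discs $D(x,2a)$ and $D(x,(e^\ell-1)a)$, and note that $(e^\ell-1)/2\ge e^{\ell/2}$.

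By Theorem 1 it suffices to bound the size of a finite family of disjoint traps for $\alpha\mu$. At most $160\alpha|\mu|$ of them have $\alpha\mu(T)>1/160$. At most $64$ are rings of outer radius greater than $1$, since each such ring contains a disc of radius $1/4$ inside $D(0,2)$. Discard all these.

**Disc traps.** Let $T=D(z,2r)$ have square $Q$, and put $m=\mu(Q)$. For $x\in Q$ and $k\in\mathbb Z$, let $\ell_k(x)$ be the length with respect to $dt/t$ of the interval
$$\{t\le r:\ 2^{k-1}m\le\mu(D(x,t))<2^km\}.$$
The discs occurring here lie in $T$. Put $g_k(x)=\alpha2^km\,\ell_k(x)$. We claim that, with $\beta_k=32(k+1)^2\alpha$,
$$\sum_{k\ge0}2^{-k}\int_T\frac{d\mu}{\tau_{\beta_k}}\ge\frac12.\tag{7}$$

Suppose first that some $g_k(x)>1/8$. Put $s=2^km\le2\mu(T)$ and $\ell=1/(8\alpha s)\ge10$. By (b), $\tau_{32\alpha}\le s$ on a disc in $T$ of measure at least $s/2$. This gives (7).

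Otherwise all $g_k\le1/8$ on $Q$. Then
$$\alpha\int_Q\log\frac{2r}{|x-y|}\,d\mu(y)=\alpha\int_0^{2r}\mu(Q\cap D(x,t))\frac{dt}t\le\frac1{160}+\frac18+\sum_{k\ge0}g_{-k}(x).$$
If $g_{-k}(x)>\frac1{4(k+1)^2}$, then (a) gives $\tau_{\beta_k}(x)\le2^{-k}m$. Hence in all cases
$$g_{-k}(x)\le\frac1{4(k+1)^2}+\frac{2^{-k}m}{8\,\tau_{\beta_k}(x)}.$$
Average over $Q$ with respect to $\mu$ and use (1) for $\alpha\mu$. Since $\frac1{160}+\frac18+\frac{\pi^2}{24}<0.6$, we again obtain (7).

So the number of disc traps is at most
$$2\sum_{k\ge0}2^{-k}\,\Phi\big(32(k+1)^2\alpha\mu\big).\tag{8}$$

**Ring traps.** Let $T$ have parameters $z,r,L$. Let $m>1/(\alpha L)$ be the $\mu$-measure of the set in (2). Choose $s_0\in2^{\mathbb Z}$ with $s_0/2\le\mu(\overline{D(z,re^L)})<s_0$. The intervals
$$\{t\in(0,L]:\ 2^{i-1}s_0\le\mu(D(z,re^{L+t}))<2^is_0\},\qquad i\ge0,$$
partition $(0,L]$. So for some $i$ the $i$-th one is longer than $\ell_T:=2^{-i-2}L$.

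With $s=2^is_0$ and $z_T=z$, we obtain radii $a_T>re^L$ and $b_T=a_Te^{\ell_T}\le re^{2L}\le1$ such that
$$s/2\le\mu(D(z_T,a_T))\le\mu(D(z_T,b_T))<s.$$
Put $w_T=\mu(T\cap D(z_T,a_T))$. Then $w_T\ge\max\big(m,(2^{i-1}-1)s_0\big)\ge2^{i-2}m$. Therefore
$$\alpha\ell_Tw_T\ge1/16,\qquad\ell_T\ge10.\tag{9}$$

Group the rings with a given $s$ into classes as follows. Take a remaining ring $T_0$ with smallest $a_T$, and write $z_0,a_0$ for its data. Its class consists of all remaining rings for which $D(z_T,a_T)$ meets $D(z_0,a_0)$. Remove this class and repeat. The discs $D(z_0,a_0)$ of different classes with the same $s$ are disjoint.

Within a class $|z_T-z_0|<2a_T$. So the concentric annuli
$$\{3a_T\le|x-z_0|<b_T-2a_T\}\subset T$$
are pairwise disjoint, and each has logarithmic width at least $\ell_T/2$. Put $b=\max_T(b_T-2a_T)$ and $\Lambda=\log(b/a_0)$. Then $\sum\ell_T\le2\Lambda$.

The disc $D(z_0,b)$ has measure less than $s$ and contains every $D(z_T,a_T)$ of the class. Hence $\sum w_T<s$. Call $A=s\Lambda$ the *strength* of the class. By (9) and Cauchy–Schwarz, the number of rings in the class is at most
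$$4\sum_T\sqrt{\alpha\ell_Tw_T}\le\sqrt{32\alpha A}.$$
In particular $A\ge1/(32\alpha)$.

If $A\ge4/\beta$, then $\tau_\beta\le s$ on $D(z_0,a_0)$ by (b). So by (6), at most $4\Phi(\beta\mu)$ classes, over all $s$, have strength at least $4/\beta$.

The strengths are bounded by a number $A_*$ depending only on $\mu$. Indeed, $A\ge4$ implies $\mu\{\tau_1\le s\}\ge s/2$, and by (6) this confines $s$ to a fixed finite set. For each such $s$ the radius $a_0$ is bounded below, because $\mu$ is non-atomic with compact support. Also $b\le1$.

Sorting the classes by $4/\beta\le A<8/\beta$, we bound the number of rings by
$$C\sqrt\alpha\sum_{\beta\in2^{\mathbb Z},\ 4/A_*\le\beta\le256\alpha}\beta^{-1/2}\,\Phi(\beta\mu).\tag{10}$$
Divide (8) and (10) by $\alpha^p$ and let $\alpha\to\infty$. Any fixed finite set of terms in (10) contributes only $O(\sqrt\alpha)$, and the proposition follows. ∎

## 4. Bounding $\Phi$ by $N$, and proof of Theorem 2

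Put $L_j=2^{j-2}$. A *well of level $j$* for $\mu$ is a disc $D(x,re^{L_j})$ of measure at most $2^{-j}$ whose *core* $D(x,r)$ has measure at least $2^{-j-2}$. A family of wells is *separated* if its wells of equal level are disjoint. Put
$$\Phi_J(\mu)=\int_{\{\sigma_\mu<2^{-J}\}}\frac{d\mu}{\sigma_\mu}.$$

**Lemma 8.** *For $J\ge3$ there is a separated family $\mathcal G$ of wells of levels $j\ge J$ with $\Phi_J(\mu)\le4\,\#\mathcal G$. Its wells are centred in the closed unit disc, and their cores have measure at least $2^{-j-1}$.*

*Proof.* Let $F_j$ be the set of $x$ in the closed unit disc for which some $r$ satisfies
$$\mu(D(x,r))\ge2^{-j-1},\qquad\mu(D(x,5re^{L_j}))\le2^{-j}.$$
We may take $r\le3$. The $5r$-covering lemma gives $n_j$ disjoint wells whose fivefold dilates cover $F_j$. So $F_j$ has outer measure at most $2^{-j}n_j$.

Since $\mu$ is non-atomic, only countably many circles have positive measure. Hence $t\mapsto\mu(D(x,t))$ is continuous for $\mu$-almost every $x$. Let such an $x$ have $\sigma_\mu(x)<2^{-k}$, with $k\ge J$. Then there are $r<R$ with $\mu(D(x,R))<2^{-k}$ and $\log(R/r)>1/m$, where $m=\mu(D(x,r))$.

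Partition $[r,R]$ into the intervals on which $2^{-j-1}\le\mu(D(x,t))<2^{-j}$. Only indices with $j\ge k$ and $2^j<1/m$ occur, and for these $\sum2^{j-1}<1/m$. So one of the intervals has logarithmic length greater than $2^{j-1}\ge L_j+\log5$. Thus $x\in F_j$ for some $j\ge k$. Consequently
$$\Phi_J(\mu)\le2\sum_{k\ge J}2^k\mu\{\sigma_\mu<2^{-k}\}\le2\sum_{k\ge J}2^k\sum_{j\ge k}2^{-j}n_j\le4\sum_{j\ge J}n_j.\qquad∎$$

**Lemma 9.** *There is an absolute $J_0\ge3$ such that every separated family of wells of levels at least $J_0$ has at most $6N(C\mu)$ members.*

*Proof.* We may assume the family is finite. Keeping at least a third of it, we may assume all levels are congruent modulo $3$. To each well attach the disc $B=D(x,\rho)$ with $\rho=re^{L_j/2}$.

Suppose the disc $B'=D(x',\rho')$ of a well of level $j'>j$ meets $B$. That well has too little mass to contain $D(x,r)$, so
$$\rho'e^{L_{j'}/2}<|x-x'|+r\le2\rho+\rho'.$$
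For large $J_0$ this gives $\rho'\le4\rho e^{-L_{j'}/2}$, and $B'$ lies in the first well. Comparing masses, at most $2^{j'}$ wells of level $j'$ are of this kind.

The diameters of all these $B'$ therefore sum to at most $8\rho\sum_{j'\ge J_0}2^{j'}e^{-L_{j'}/2}$, which is less than $\rho/2$ for large $J_0$. So we can choose $t\in(\rho/2,\rho)$ such that the boundary of $G=D(x,t)$ misses every $B'$ of higher level.

Any two of the discs $G$ are now disjoint or nested, and the inner one has the higher level. They form a forest under inclusion. At least half of its vertices have at most one child.

For such a vertex $G$, let $\varphi$ equal $1$ on the core and $0$ outside $G$. If $G$ has a child $G'$, let $\psi$ equal $0$ on $G'$ and $1$ outside the well of $G'$. Otherwise let $\psi=1$. In both functions interpolate linearly in the logarithm of the radius. Then $u=\varphi\psi$ satisfies
$$\int|\nabla u|^2\le C2^{-j},\qquad\int u^2d\mu\ge2^{-j-2}-2^{-j-3}.$$
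These functions vanish outside the pairwise disjoint sets $G\setminus G'$. So there are at most $N(C\mu)$ of them. ∎

The two lemmas give
$$\Phi(\mu)\le2^{J_0}|\mu|+24N(C\mu).\tag{11}$$

**Proof of Theorem 2.** Let $\mu$ now be any non-atomic measure. Suppose $|\mu|=\infty$, and put $l_j=(3/2)^j$. The sets $\{e^{2l_j}\le|x|\le e^{3l_j}\}$ cover a neighbourhood of infinity, and $\sum1/l_j<\infty$. So for each $\alpha>0$, infinitely many of the annuli $\{e^{l_j}<|x|<e^{4l_j}\}$ are traps for $\alpha\mu$. Hence $N(\alpha\mu)=\infty$.

If $\mu$ is finite, logarithmic cut-offs show that $N(\mu)$ can be computed with test functions supported away from $0$. This class and the Dirichlet integral are invariant under the inversion $x\mapsto x/|x|^2$, so $N$ is invariant too. Splitting $\mu$ at the unit circle and using (3) gives
$$N(\mu)\le2N(2\mu^\flat),\qquad N(\mu^\flat)\le2N(2\mu).\tag{12}$$
Now apply Proposition 7 to $\mu^\flat$ and (11) to $\alpha\mu^\flat$. ∎

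## 5. Proof of Theorem 3

We use the classical fact that (W) holds for bounded, compactly supported potentials (see [BL]). For $M\ge1$ put
$$V_M=V\mathbf 1_{\{V\le M,\ |x|\le M\}},\qquad W_M=V-V_M,$$
$$\Theta(V)=\limsup_{\alpha\to\infty}\alpha^{-1}N(\alpha V),\qquad\delta(V)=\lim_{M\to\infty}\Theta(W_M).$$
Theorem 3 follows by combining the next three lemmas, since $\int V^\flat=\int V$.

**Lemma 10.** *(W) holds if and only if $\delta(V)=0$.*

*Proof.* Since $V\ge V_M$, we always have $\liminf\alpha^{-1}N(\alpha V)\ge\frac1{4\pi}\int V$. If $\delta(V)=0$, then (3) gives the matching upper bound. For the converse we prove
$$\Theta(V)\ge\frac1{4\pi}\int V+\frac14\delta(V).\tag{13}$$

Fix $M$ and $\varepsilon\in(0,1/4)$. Let $W\ge0$ be bounded with compact support, and give $H^1$ the norm $E_\kappa^{1/2}$ with $\kappa>0$. Let $A,B:H^1\to L^2$ be multiplication by $\sqrt{\alpha V_M}$ and $\sqrt{\alpha W}$. Write $n(s,\cdot)$ for the number of singular values greater than $s$, so that $n(s,A)=N_\kappa(\alpha V_M/s^2)$.

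For $\Lambda>1$, let $\Pi_-$, $\Pi$ and $\Pi_+$ be the Fourier projections onto frequencies below, inside and above the band $\sqrt\alpha/\Lambda\le|\xi|\le\Lambda\sqrt\alpha$. Then
$$\|A\Pi_+\|^2\le M/\Lambda^2,\qquad\|B\Pi\|_{HS}^2\le\alpha\log\Lambda\int W.$$

To treat $A\Pi_-$, cover $\{|x|\le M\}$ by disjoint squares of side $K/\sqrt\alpha$. Choose $K=K(M,\varepsilon)$ so that at most $\varepsilon\alpha/3$ squares are needed for large $\alpha$. If $u=\Pi_-u$ is $L^2$-orthogonal to affine functions on each square, then
$$\|Au\|^2\le CMK^4\alpha^{-1}\|\nabla^2u\|^2\le CMK^4\Lambda^{-2}\|\nabla u\|^2.$$
So for a suitable $\Lambda=\Lambda(M,\varepsilon)$ and all large $\alpha$, uniformly in $\kappa$ and $W$,
$$n(2\varepsilon,A\Pi^\perp)+n(\varepsilon,B\Pi)\le\mathcal E:=\varepsilon\alpha+\varepsilon^{-2}\alpha\log\Lambda\int W.$$

Consider $S=(A,B)$ and $S_0=(A\Pi,B\Pi^\perp)$ as operators into $L^2\oplus L^2$. The second is an orthogonal sum. Ky Fan's inequality $n(s+t,X+Y)\le n(s,X)+n(t,Y)$ gives
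$$n(1,S)\ge n(1+3\varepsilon,A\Pi)+n(1+3\varepsilon,B\Pi^\perp)-\mathcal E\ge n(1+5\varepsilon,A)+n(2,B)-2\mathcal E.$$
Here $n(1,S)=N_\kappa(\alpha(V_M+W))$. Let $\kappa\downarrow0$, and then let $W\uparrow W_{M'}$ with $M'\ge M$. Dividing by $\alpha$ and taking the upper limit, we find
$$\Theta(V)\ge\frac{\int V_M}{4\pi(1+5\varepsilon)^2}+\frac14\Theta(W_{M'})-2\varepsilon-2\varepsilon^{-2}\log\Lambda\int W_{M'}.$$
Letting $M'\to\infty$, then $\varepsilon\to0$, then $M\to\infty$ proves (13). ∎

**Lemma 11.** *$\delta(V)=0$ if and only if $\delta(V^\flat)=0$.*

*Proof.* By (3), $\Theta(V\mathbf 1_F)\le2\Theta(W_M)+\frac1{2\pi}\int_FV_M$. So $\delta(V)=0$ if and only if $\Theta(V\mathbf 1_{F_k})\to0$ for every sequence of measurable sets $F_k$ decreasing to a null set.

The map $\vartheta$ is at most two-to-one, and both images and preimages under it preserve such sequences. Moreover $(V\mathbf 1_{\vartheta^{-1}F})^\flat=V^\flat\mathbf 1_F$ and $F\subset\vartheta^{-1}\vartheta F$. The lemma now follows from (12). ∎

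**Lemma 12.** *Let $V$ be supported in the closed unit disc. Then $\delta(V)=0$ if and only if $\alpha^{-1}\Phi(\alpha V)\to\frac1{2e}\int V$.*

*Proof.* Let $x$ be a Lebesgue point with $V(x)>0$. Then $\alpha\int_{D(x,t/\sqrt\alpha)}V=(1+o(1))\pi V(x)t^2$, uniformly for bounded $t$. Hence
$$\sqrt\alpha\,R_{\alpha V}(x)\to\min_{t>0}\,t\exp\frac1{\pi V(x)t^2}=\Big(\frac{2e}{\pi V(x)}\Big)^{1/2},\qquad\sigma_{\alpha V}(x)\to2e.$$
By dominated convergence, $\alpha^{-1}(\Phi-\Phi_J)(\alpha V)\to\frac1{2e}\int V$ for each $J\ge0$. So
$$\eta(V):=\limsup_{\alpha\to\infty}\alpha^{-1}\Phi_J(\alpha V)$$
does not depend on $J$. We must show that $\delta(V)=0$ if and only if $\eta(V)=0$. We may assume $V\ne0$.

*Suppose $\delta(V)=0$.* Apply Lemma 8 to $\alpha V$, with $J\ge J_0$ and $\alpha\int V>1$. The resulting wells have radius at most $2$, so they lie in $D(0,3)$.

Each of them either is a well for $\alpha W_M$ or has a core of $\alpha V_M$-measure at least $2^{-j-2}$. Lemma 9 counts the first kind. For the second kind $\pi\alpha Mr^2\ge2^{-j-2}$, so by comparing areas there are at most $C\alpha M2^je^{-2L_j}$ of level $j$. Hence
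$$\eta(V)\le C\,\Theta(W_M)+CM\sum_{j\ge J}2^je^{-2L_j}.$$
Let $J\to\infty$ and then $M\to\infty$ to get $\eta(V)=0$.

*Suppose $\eta(V)=0$.* Fix $M$ and $\Lambda$, and put $\nu=\alpha W_M$ and $\mu=2\alpha V$. Cover the unit disc by at most $C(1+\alpha/\Lambda^2)$ squares of diameter $\Lambda/\sqrt\alpha$. In each square, the points with $R_\nu(x)>\Lambda/\sqrt\alpha$ contribute at most $1$ to $\Phi(\nu)$.

Now let $R_\nu(x)\le\Lambda/\sqrt\alpha$ and $\sigma:=\sigma_\nu(x)<2^{-J}$. At $\nu$-almost every such point (every Lebesgue point with $W_M(x)>0$), the infimum defining $R_\nu(x)$ is attained at some $r$, and $\nu(D(x,r))\le\sigma$. Since $\mu\ge2\nu$, it follows that $R_\mu(x)\le R_\nu(x)e^{-1/(2\sigma)}$. For $J=J(M,\Lambda)$ large we get
$$\sigma_\mu(x)\le2\sigma+2\pi M\Lambda^2e^{-1/\sigma}\le3\sigma.$$
Therefore
$$\Phi_J(\alpha W_M)\le C(1+\alpha/\Lambda^2)+2\Phi_{J-2}(2\alpha V).$$
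So $\eta(W_M)\le C/\Lambda^2$ for every $\Lambda$. Thus $\eta(W_M)=0$, that is, $\alpha^{-1}\Phi(\alpha W_M)\to\frac1{2e}\int W_M$. Proposition 7 now gives $\Theta(W_M)\le C\int W_M$, which tends to $0$ as $M\to\infty$. ∎

## 6. Proof of Theorem 4

Clearly 2 implies 1.

**1 implies 3.** By Section 4, $\mu$ is finite. By (12) and Theorem 1, $P_1(\varepsilon\mu^\flat)<\infty$ for some $\varepsilon>0$. So (4) holds for $\varepsilon\mu^\flat$ under finitely many linear conditions. There are no atoms, so these conditions are means over squares and circles, which are continuous on $H^1$.

Subtracting from $u$ a combination of finitely many fixed test functions, we get $\int u^2d\mu^\flat\le C(\mu)E_1(u)$ for all $u$. Hence $N_{1/8}(\varepsilon'\mu^\flat)=0$ for small $\varepsilon'$. The lower bound in Theorem 1 gives 3.

**3 implies 2.** Let $\omega$ be normalized arc length on the unit circle, and put $\bar u=\int u\,d\omega$. Apply Lemma 5, with $W=[-2,2)^2$ and the measure $\varepsilon\mu^\flat$, to $u(x)$ and to $u(x/|x|^2)$. Since $|u_W-\bar u|^2\le C\int_W|\nabla u|^2$, we obtain a constant $K=K(\mu)$ with
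$$\int|u-\bar u|^2d\mu\le K\int|\nabla u|^2.\tag{14}$$
Thus $N(\alpha\mu)\le1$ for $\alpha\le1/K$. Also $N(\alpha\mu)\ge1$, because for any nonzero measure all large discs centred at $0$ are traps. By (14) and the KLMN theorem, the form is closed on $H^1$ for small $\alpha$.

**Asymptotics.** Normalize $|\mu|=1$. Write $\lambda(\alpha)=-k^2$ and $L=\log(1/k)$. Let $\mathcal J$ be the embedding of $(H^1,E_k)$ in $L^2(\mu)$, and let $X=\mathcal J\mathcal J^*$. This operator has kernel $\frac1{2\pi}K_0(k|x-y|)$. The variational principle gives $\|X\|=1/\alpha$, so $k\to0$ as $\alpha\to0$.

Let $\Pi$ be the projection onto mean-zero functions in $L^2(\mu)$. Put $a=\langle X1,1\rangle$ and $b=\|\Pi X1\|$. By (14), $\|\Pi\mathcal J\|^2\le K$. The block form of $X$ then gives
$$a\le\frac1\alpha\le a+K,\qquad\frac1\alpha\le a+\frac{b^2}{a-K}\quad\text{if }a>K.\tag{15}$$

As $k\downarrow0$, the function $K_0(kd)+\log k$ decreases to $\log2-\gamma-\log d$. By monotone convergence,
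$$2\pi a-L\to\log2-\gamma-I,\qquad I=\iint\log|x-y|\,d\mu\,d\mu\in(-\infty,\infty].\tag{16}$$
Here $I<\infty$ exactly when $\int\log_+|x|\,d\mu<\infty$. If $I=\infty$, then (15) and (16) give $ke^{2\pi/\alpha}\to0$, which is the assertion with $C_\mu=0$.

Let $I<\infty$. The functional $u\mapsto\bar u$ is represented in $(H^1,E_k)$ by
$$U(x)=\tfrac1{2\pi}I_0\big(k\min(|x|,1)\big)\,K_0\big(k\max(|x|,1)\big),$$
where $I_0$ and $K_0$ are the modified Bessel functions. By (14), $E_k(\mathcal J^*1-U)\le K$. Hence $b\le K+\|\Pi U\|_{L^2(\mu)}$.

For small $k$ we have $|U(x)-U(1)|\le C\min(L,1+\log_+|x|)$. Dominated convergence gives $\|\Pi U\|^2_{L^2(\mu)}=o(L)$, so $b^2=o(a)$. Now (15) gives $1/\alpha=a+o(1)$, and (16) yields
$$k^2e^{4\pi/\alpha}\to4e^{-2\gamma-2I}=C_\mu.\qquad∎$$
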